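\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PU}{{\rm PU}}
\newcommand{\Oc}{\mathcal O}

\title{The smallest non-arithmetic lattices in $\PU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the non-arithmetic lattices in $\PU(2,1)$ whose orbifold Euler characteristic is at most $1/48$. There are exactly three, all constructed by Mostow, and the smallest has Euler characteristic $61/3528$. Nothing is assumed about generators, torsion or cusps. The proof attaches a ramified holomorphic self-map of the ball to any non-arithmetic lattice, and recovers the lattice from the ramification divisor of that map.
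\end{abstract}

\section{Introduction}

By theorems of Margulis, Corlette and Gromov--Schoen, non-arithmetic lattices in simple Lie groups occur only in real and complex hyperbolic geometry. The complex case is poorly understood even in dimension two. The first examples in $\PU(2,1)$ are due to Mostow~\cite{Mo1}, and the construction of Deligne and Mostow~\cite{DM,Mo2} gives nine commensurability classes. Deraux, Parker and Paupert found five more in~\cite{DPP1}, and raised the total to 22 in~\cite{DPP2}. A further example appears in~\cite{Yu}.

All these lattices were found inside chosen families of complex reflection groups. Such methods say nothing about a lattice outside the family, so they cannot show that any part of the list is complete. This paper proves that the beginning of the list is complete.

We order lattices by their orbifold Euler characteristic $\chi(\Gamma)$. In holomorphic curvature $-1$, the covolume of $\Gamma$ is $8\pi^2\chi(\Gamma)/3$. For arithmetic lattices one has Prasad's volume formula, and Stover used it to show that the least value of $\chi$ is $1/288$, and $1/72$ in the non-cocompact case~\cite{St1,St2}. There is no such formula for non-arithmetic lattices. The published lower bounds known to us are those valid for all lattices: $\chi\geqslant 1/5184$ in the cocompact case (deduced in~\cite{St2} from work of Xiao), and covolume at least $1/4$ otherwise~\cite{Pa}.

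Our main result is the following.

\begin{theorem}\label{thm:main}
Up to conjugation, there are exactly three non-arithmetic lattices $\Gamma<\PU(2,1)$ with $\chi(\Gamma)\leqslant 1/48$. They are the following groups of Mostow.
$$
\begin{array}{c|c|c}
\text{Group}&\text{Deligne--Mostow weights}&\chi\\ \hline
\Gamma(3,5/42)&(7,7,7,29,34)/42&61/3528\\
\Gamma(3,1/12)&(4,4,4,17,19)/24&11/576\\
\Gamma(3,1/30)&(5,5,5,22,23)/30&37/1800
\end{array}
$$
\end{theorem}

\begin{corollary}
The least covolume of a non-arithmetic lattice in $\PU(2,1)$ is $61\pi^2/1323$, and it is attained only by the conjugates of $\Gamma(3,5/42)$.
\end{corollary}

Thus $\Gamma(3,5/42)$ plays the role that the $(2,3,13)$ triangle group plays among Fuchsian groups. Since $61/3528>1/72$, non-arithmetic lattices do not compete in the minimal volume problems of~\cite{Pa} and~\cite{St2}. The theorem does not decide whether the number of non-arithmetic commensurability classes is finite, and it says nothing in higher dimension.

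The proof uses non-arithmeticity as a source of geometry. By work of Bader--Fisher--Miller--Stover~\cite{BFMS} and Baldi--Ullmo~\cite{BU}, some Galois conjugate of $\Gamma$ underlies a non-unitary variation of Hodge structure. We show that its period map is a self-map of the ball, whose Jacobian vanishes along a divisor $R$ that avoids the cusps. Each component of $R$ contributes a definite amount to $\chi(\Gamma)$. When $\chi(\Gamma)\leqslant1/48$, the components must be mirrors of complex reflections, there are only two orbits of them, and their stabilizers generate one of Mostow's groups. In particular the reflections are produced by the argument, not assumed. No computer is used.

Several of the ingredients have precedents. Harmonic maps attached to Galois conjugates were used by Klingler~\cite{Kl} and Yeung~\cite{Ye} to prove that fake projective planes are arithmetic. Ramified maps between Deligne--Mostow quotients go back to Mostow (see~\cite{To}). Intersection numbers of conjugate structures were used as commensurability invariants by Kappes--M\"oller~\cite{KM} and McMullen~\cite{McM}. Hu and Zhang~\cite{HZ} use a Wronskian of the conjugate variation to count totally geodesic submanifolds. Our equations along mirrors are of the same kind as the proportionality relations of~\cite{BHH}.

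Sections~\ref{sec:geom} and~\ref{sec:lattices} contain background, and a characterization of Mostow's groups by a pair of mirrors. In Section~\ref{sec:divisor} we construct $R$ for an arbitrary non-arithmetic lattice. Its combinatorics for small covolume are determined in Section~\ref{sec:comb}, and the proof is concluded in Section~\ref{sec:conclusion}.

\section{Complex hyperbolic geometry}\label{sec:geom}

General references for this section are~\cite{Go} and~\cite{Ru}.

\subsection{Complex hyperbolic space}

Let $\B\subset\C^2$ be the unit ball, and let $\omega$ be its invariant K\"ahler form, scaled to be the Chern form of the canonical bundle $K$. A \emph{line} is a complex geodesic. The restriction of $\omega$ to a line is $3/2$ times the Chern form of the canonical bundle of that line. A line fixed pointwise by a non-trivial element of a discrete group is a \emph{mirror}. Its \emph{order} is the order of its pointwise stabilizer, which is cyclic.

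We use the Schwarz lemma in the following form~\cite[Chapter 8]{Ru}. A holomorphic map $f:\B\to\B$ satisfies $f^*\omega\leqslant\omega$. If $df$ preserves the length of a non-zero vector, then $f$ is isometric on the line tangent to that vector. If $f^*\omega=\omega$, then $f$ is an automorphism.

Let $C$ be a compact irreducible curve in a smooth quotient of $\B$, and let $g$ be the genus of its normalization. Then $g\geqslant2$ and
\begin{equation}\label{eq:schwarz}
K\cdot C\leqslant 3(g-1),
\end{equation}
with equality if $C$ is totally geodesic. If $C$ is also smooth, adjunction gives $C^2=1-g$.

\subsection{Orbifold curves}

Let $\Oc$ be a compact hyperbolic orbifold curve. We write $h=-\chi(\Oc)>0$, and $N$ for the least common multiple of the orders of its cone points. The degree of any orbifold line bundle on $\Oc$ lies in $\frac1N\Z$; in particular $h\in\frac1N\Z$. The following facts are read off from the formula $h=2g-2+\sum(1-1/z_i)$.

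\begin{lemma}\label{lem:orb}
\begin{enumerate}
\item Choose $n\geqslant1$ points of $\Oc$, of orders $z_1,\dots,z_n$, and let $c=h+\sum 1/z_i$, so that $-c$ is the Euler characteristic of their complement. Then $c\geqslant n/6$. If $n=1$, then either $c\geqslant1/4$, or $c=1/6$ and $\Oc$ is a sphere of signature $(2,3,z_1)$. If $n\geqslant2$ and $c<3/4$, then $n=2$ and $c\in\{1/2,2/3\}$.
\item If $h<1/8$, then $\Oc$ is a sphere of signature $(2,3,z)$ with $7\leqslant z\leqslant23$, or $(2,4,5)$, $(2,4,6)$, $(2,4,7)$, $(2,5,5)$, $(3,3,4)$.
\item If $h<1/16$, then the signature is $(2,3,7)$, $(2,3,8)$, $(2,3,9)$ or $(2,4,5)$, and $h=1/N$.
\end{enumerate}
\end{lemma}

\section{Discrete groups and lattices}\label{sec:lattices}

\subsection{Lattices and arithmeticity}

A field automorphism $\sigma$ of $\C$ acts on ${\rm PGL}_3(\C)$ through matrix entries. The following is a consequence of~\cite[Theorem 1.5]{BFMS} and~\cite[Theorem 1.3.1]{BU}, which rest on work of Simpson and Esnault--Groechenig. It is stated in essentially this form in~\cite[\S2.2]{HZ}.

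\begin{theorem}\label{thm:vhs}
Let $\Gamma<\PU(2,1)$ be a non-arithmetic lattice. There is an automorphism $\sigma$ of $\C$, acting non-trivially on $\mathbb Q({\rm tr\,Ad}\,\Gamma)$, with the following property. On a finite index subgroup of $\Gamma$, the representation $\rho(\gamma)=\sigma(\gamma)$ lifts to a non-unitary representation in ${\rm SL}_3(\C)$ which underlies a polarizable complex variation of Hodge structure.
\end{theorem}

Note that $\rho$ is injective, has Zariski dense image, and preserves unipotence and the multiplicities of eigenvalues.

\subsection{Intersection numbers}\label{sec:int}

Given a lattice $\Gamma$, choose a torsion-free normal subgroup $\Gamma_0$ of finite index whose parabolic elements are unipotent. In the non-arithmetic case we also require that Theorem~\ref{thm:vhs} applies to $\Gamma_0$. Let $G=\Gamma/\Gamma_0$ and $X=\Gamma_0\backslash\B$. The toroidal compactification $\overline X=X\cup D$ is a smooth projective surface, and $D$ is a possibly empty union of disjoint elliptic curves of negative self-intersection~\cite{Mok}. From now on $K$ denotes $K_{\overline X}+D$. Proportionality~\cite{Mu} gives
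$$K^2=3\,|G|\,\chi(\Gamma).$$

Let $C\subset X$ be a compact irreducible curve. Let $e$ be the order of its pointwise stabilizer in $G$, and let $G_C$ be its stabilizer modulo its pointwise stabilizer. The quotient of the normalization of $C$ by $G_C$ is an orbifold curve $\Oc_C$, with invariants $h$ and $N$ as above. For a divisor $E$ we set
$$\langle E,C\rangle=(E\cdot C)/|G_C|.$$
If $e\geqslant2$, then $C$ is smooth and its lifts to $\B$ are mirrors of order $e$. We then call $C$ a mirror as well, and we have
\begin{equation}\label{eq:mirror}
\langle K,C\rangle=3h/2,\qquad \langle C,C\rangle=-h/2 .
\end{equation}

\subsection{Mostow's lattices}\label{sec:mostow}

The positive integer solutions of $1/w+1/z=1/6$ with $w\leqslant z$ are
$$(w,z)=(7,42),\ (8,24),\ (9,18),\ (10,15),\ (12,12).$$
For each of them, let $\Gamma_w$ be the lattice attached in~\cite{Mo2} to the weights
$$\mu=\Bigl(\frac16,\ \frac16,\ \frac16,\ \frac56-\frac1w,\ \frac56-\frac1z\Bigr)$$
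and the group $S_3$ permuting the first three. It is Mostow's group $\Gamma(3,1/w-1/z)$, and it is cocompact. The quotient $\Gamma_w\backslash\B$ is the space of $\mu$-stable $5$-tuples $(x_1,\dots,x_5)$ in $\mathbb P^1$, modulo ${\rm PGL}_2\times S_3$. Before dividing by $S_3$, the cone angle along $x_i=x_j$ is $2\pi(1-\mu_i-\mu_j)$. Summing over strata as in~\cite{McM} gives the known value (see also~\cite{Sa})
\begin{equation}\label{eq:chi}
\chi(\Gamma_w)=\frac16\Bigl[2-\Bigl(2+\frac3w+\frac3z\Bigr)+\Bigl(\frac2w+\frac2z+\frac6{wz}\Bigr)+\frac14\Bigr]=\frac1{72}+\frac1{wz}\leqslant\frac1{48}.
\end{equation}

Say that two lines $L,L_0$ form a \emph{$(w,z)$-pair} for a lattice $\Gamma$ if they meet orthogonally at a point $p$, and:
\begin{itemize}
\item $L$ is a mirror of order $w$, and its stabilizer $\Lambda$ acts on it as the $(2,3,z)$ triangle group, with $p$ a point of order $z$;
\item $L_0$ is a mirror of order $z$, and its stabilizer $\Lambda_0$ acts on it as the $(2,3,w)$ triangle group, with $p$ a point of order $w$.
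\end{itemize}

\begin{proposition}\label{prop:pair}
If $\Gamma$ has a $(w,z)$-pair, where $1/w+1/z=1/6$ and $w\leqslant z$, then $\Gamma$ contains a conjugate of $\Gamma_w$.
\end{proposition}

\begin{proof}
We first show that $\langle\Lambda,\Lambda_0\rangle$ depends only on $(w,z)$, up to conjugation. Move $L$ and $L_0$ to the coordinate axes. Diagonal matrices rotate the two axes independently, so we may put both triangle groups in a standard position.

The stabilizer of $L$ in $\PU(2,1)$ is a central extension of ${\rm Aut}(L)$ by ${\rm U}(1)$. Hence two candidates for $\Lambda$ differ by a homomorphism from the $(2,3,z)$ triangle group to ${\rm U}(1)$ modulo the $w$-th roots of unity. This homomorphism kills the rotation of order $z$ about $p$, because both candidates contain the reflections of order $z$ in $L_0$. That rotation normally generates the triangle group, so the two candidates coincide. The same argument applies to $\Lambda_0$.

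It remains to find a $(w,z)$-pair whose stabilizers generate $\Gamma_w$. The curve $x_1=x_4$ in $\Gamma_w\backslash\B$ is the image of a mirror of order $w$. It is the Deligne--Mostow curve of weights $(\frac16,\frac16,1-\frac1w,\frac56-\frac1z)$ modulo the exchange of the first two points, so its signature is $(2,3,z)$. Likewise $x_2=x_5$ has order $z$ and signature $(2,3,w)$. The two curves meet at one point only, and their lifts form a $(w,z)$-pair there. No two lifts of the same curve meet, since $\mu_1+\mu_2+\mu_4$ and $\mu_1+\mu_2+\mu_5$ exceed $1$.

Let $Y$ and $Y_0$ be the reduced preimages of the two curves in a smooth cover $X$, and let $E=wY+zY_0$. A component $C$ of $Y$ has $h=1/6-1/z=1/w$, so by~\eqref{eq:mirror}
$$\langle E,C\rangle=-wh/2+z\cdot(1/z)=1/2.$$
The same holds for the components of $Y_0$. Thus $E$ is nef and $E^2>0$. By Nori's Lefschetz theorem~\cite[\S2]{No}, the support of such a divisor is connected and its fundamental group surjects onto $\pi_1(X)$. So the preimage of $E$ in $\B$ is connected.

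Therefore the graph whose vertices are the lines of this preimage, and whose edges are their intersection points, is connected. The group $\Gamma_w$ acts on it with quotient a single edge, so it is generated by the stabilizers of two adjacent vertices.
\end{proof}

\section{Construction of the ramification divisor}\label{sec:divisor}

In this section $\Gamma$ is an arbitrary non-arithmetic lattice, and $\rho$ is given by Theorem~\ref{thm:vhs}.

\subsection{The conjugate period map}

\begin{proposition}\label{prop:f}
We may choose $\sigma$ and coordinates so that $\rho(\Gamma)\subset\PU(2,1)$, and so that there is a $\rho$-equivariant holomorphic map $f:\B\to\B$ of generic rank two. The map $f$ is not an automorphism.
\end{proposition}

\begin{proof}
The local system is irreducible and non-unitary, so its Hodge numbers are $(1,2)$, $(2,1)$ or $(1,1,1)$. Composing $\sigma$ with complex conjugation reverses them. We may therefore assume that the smallest step of the Hodge filtration has rank one, and it defines a holomorphic map $f:\B\to\mathbb P^2$. On an irreducible local system, the Hodge filtration is unique up to a shift and the polarization is unique up to a scalar~\cite{De}. Hence $\rho(\Gamma)$ lies in the projective unitary group of the polarization, and $f$ is equivariant under all of $\Gamma$.

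The map $f$ is not constant, since $\rho(\Gamma)$ is Zariski dense. Suppose that its generic rank is one, so that near a general point its image is a germ of plane curve $Y$. The projective vector fields tangent to $Y$ form a proper subspace of $\mathfrak{sl}_3$. By analytic continuation this subspace is invariant under ${\rm Ad}\,\rho(\Gamma)$, so it is zero. Thus $Y$ is not an orbit of a one-parameter group, and in particular it is not a line or a conic.

We now use Halphen's theory of plane curves (see~\cite[\S1.4]{OT}). The cube of the projective curvature of $Y$ is a projectively invariant rational function of its $7$-jet, and it is constant only for orbits of one-parameter groups. Composing it with $f$ gives a non-constant $\Gamma$-invariant meromorphic function on $\B$, with the same level curves as $f$. This function descends to $X$. It extends to $\overline X$ by Levi's theorem, because $D$ can be contracted to points.

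By Stein factorization, some Zariski open subset of $X$ is then a fibre bundle over a curve, with connected fibres contained in level curves. The image $\Pi$ in $\Gamma_0$ of the fundamental group of a fibre is a normal subgroup. It is non-trivial, because a quasi-projective curve has no non-constant holomorphic map to $\B$. Hence $\rho(\Pi)$ is Zariski dense. But $f$ is constant on a lift of the fibre, so $\rho(\Pi)$ fixes a point of $\mathbb P^2$, a contradiction.

So $f$ has generic rank two. This excludes the type $(1,1,1)$, where Griffiths transversality bounds the rank by one. In type $(1,2)$, the map $f$ takes its values in the ball defined by the polarization. If $f$ were an automorphism, $\rho$ would be conjugate to the inclusion, and $\sigma$ would fix every adjoint trace.
\end{proof}

The zero divisor of the Jacobian of $f$ is $\Gamma$-invariant. We denote it by $\widetilde R$, and we denote by $R$ the corresponding $G$-invariant divisor on $X$. The Jacobian identifies $f^*K$ with $K-R$.

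\subsection{Behaviour at the cusps}

\begin{lemma}\label{lem:cusp}
The divisor $R$ is compact. The classes $K$ and $A=K-R$ on $\overline X$ are represented by $\omega$ and $f^*\omega$, in the sense that their intersection numbers are given by integrating these forms over $X$.
\end{lemma}

\begin{proof}
The stabilizer of a cusp in $\Gamma_0$ is a lattice in a Heisenberg group. Its image under $\rho$ is a non-abelian unipotent group, so it also lies in a Heisenberg group. Use Siegel coordinates ${\rm Im}\,\xi>|\zeta|^2$ in the source and ${\rm Im}\,v>|u|^2$ in the target, and write $f=(u,v)$. We may assume that the centre of the cusp group is generated by $\xi\mapsto\xi+1$, so that $(\zeta,q)$ with $q=e^{2\pi i\xi}$ are local coordinates on $\overline X$. This generator maps to $v\mapsto v+\tau$, with $\tau$ real and non-zero.

The function $\exp(2\pi iv/|\tau|)$ is a bounded nowhere vanishing function of $(\zeta,q)$ for $q\neq0$, with winding number ${\rm sign}(\tau)$ around $q=0$. Hence $\tau>0$, and $v-\tau\xi$ extends holomorphically across $q=0$. Since $|u|^2<{\rm Im}\,v$ grows only logarithmically, $u$ extends as well.

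Let $u_0(\zeta)$ be the value of $u$ at $q=0$. By equivariance, translating $\zeta$ by an element of the horizontal lattice changes $u_0$ by a constant. These constants are not all zero, since the image group is non-abelian. So $u_0'$ is a doubly periodic entire function, and it is a non-zero constant.

The Jacobian $\partial(u,v)/\partial(\zeta,\xi)$ therefore extends across $q=0$ with value $\tau u_0'\ne0$. Thus $R$ avoids a neighbourhood of $D$, and $du\wedge dv$ is a local frame of $A$ there. The squared norms of the frames $d\zeta\wedge d\xi$ and $du\wedge dv$ are constant multiples of $({\rm Im}\,\xi-|\zeta|^2)^3$ and $({\rm Im}\,v-|u|^2)^3$. Both have the form $(-a\log|q|+\text{smooth})^3$ with $a>0$. Such metrics are good in the sense of Mumford, and the last assertion follows from~\cite[Theorem 1.4]{Mu}.
\end{proof}

\subsection{A formula for the Euler characteristic}

The class of $R$ is represented by $\eta=\omega-f^*\omega$, which is semi-positive by the Schwarz lemma. For a component $C$ of $R$, of multiplicity $m$, we set
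$$k=\langle K,C\rangle,\qquad \alpha=\langle A,C\rangle\geqslant0,\qquad r=\langle R,C\rangle=k-\alpha\geqslant0 .$$
We call $C$ \emph{contracted} if $\alpha=0$, that is, if $f$ is constant on each lift of $C$.

\begin{proposition}\label{prop:volume}
We have $A^2>0$, some component of $R$ is not contracted, and
\begin{equation}\label{eq:volume}
3\chi(\Gamma)=\frac{A^2}{|G|}+\sum_C\frac me\,(k+\alpha),
\end{equation}
where $C$ runs over representatives of the $G$-orbits of components of $R$.
\end{proposition}

\begin{proof}
We have $A^2=\int(f^*\omega)^2>0$ because $f$ has generic rank two. Similarly $R^2=\int\eta^2\geqslant0$. Since $f$ is not an automorphism, $K\cdot R=\int\omega\wedge\eta>0$. The Hodge index theorem now gives $A\cdot R>0$, so some component is not contracted. The formula follows from $K^2=A^2+K\cdot R+A\cdot R$, since the orbit of $C$ has $|G|/(e|G_C|)$ elements.
\end{proof}

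\subsection{Behaviour along mirrors}\label{sec:local}

In this subsection we assume that all components of $R$ are mirrors, so that $\widetilde R$ is a union of lines. Let $C$ be a component and $L$ a lift of $C$. Put $h'=2\alpha/3$. By~\eqref{eq:mirror} we have $0\leqslant h'\leqslant h$.

For $p\in L$, let $z_p$ be the order of its image in $\Oc_C$, and let $M_p$ be the sum of the multiplicities of the other lines of $\widetilde R$ through $p$. We call $p$ a \emph{crossing} if $M_p>0$. Sums over $p$ are taken over $\Oc_C$. Distinct lines meet transversally, so computing $r$ with~\eqref{eq:mirror} gives
\begin{equation}\label{eq:I}
I:=\sum_p\frac{M_p}{z_p}=\frac{mh}2+\frac32(h-h').
\end{equation}
In particular $0<I\leqslant 2mh$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Suppose that $L$ is not contracted. There are integers $t_p\geqslant1$ and $s_p\geqslant0$ with $M_p=s_p+t_p-1$, such that
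\begin{equation}\label{eq:st}
h-h'=\sum_p\frac{t_p-1}{z_p},\qquad S:=\sum_p\frac{s_p}{z_p}=\frac{(m+1)h-h'}2>0 .
\end{equation}
\item Suppose that $L$ is contracted. Then $m=2t-1$, where $t$ is the order of vanishing of $f-f(L)$ along $L$. Through every crossing of $L$ passes a line that is not contracted.
\item Suppose that exactly two lines $L,L'$ pass through $p$, and that $L$ is not contracted. Then the lines are orthogonal, and the order $e'$ of $L'$ divides $z_p$. If $L'$ is contracted, with multiplicity $2t-1$, then $s_p=t_p=t$. If $L'$ is not contracted, with multiplicity $m'$, then $s_p=0$ and $t_p=m'+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates $(x,y)$ with $L=\{y=0\}$, and write $f=(u,v)$.

1. The image under $\rho$ of a reflection in $L$ is non-trivial and fixes $f(L)$. So $f(L)$ lies in a line $L^*$, which we take to be $\{v=0\}$. Write $v=y^b(\psi(x)+O(y))$ with $\psi\not\equiv0$. The Jacobian of $f$ is
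$$b\,y^{b-1}\bigl(u_x(x,0)\,\psi(x)+O(y)\bigr).$$
Thus $m=b-1$. Let $t_p$ be the local degree of $f|_L$ at $p$, and let $s_p$ be the order of $\psi$ at $p$. Then $M_p=s_p+t_p-1$. The pull-back of the canonical bundle of $L^*$ has degree $2\alpha/3=h'$ on $\Oc_C$. Counting the zeros of $d(f|_L)$ gives the first formula in~\eqref{eq:st}. The second is obtained by subtracting it from~\eqref{eq:I}.

2. Take $f(L)$ to be the origin, and write $f=y^t(\varphi(x)+O(y))$ with $\varphi:L\to\C^2$ not identically zero. The span of the values of $\varphi$ is invariant under the subgroup $\rho({\rm Stab}_\Gamma L)$ of ${\rm U}(2)$. This subgroup is non-abelian because $\rho$ is injective, so the span is $\C^2$ and $\varphi\wedge\varphi'\not\equiv0$. The Jacobian of $f$ is
$$\pm\,t\,y^{2t-1}\bigl(\varphi\wedge\varphi'+O(y)\bigr).$$
Hence $m=2t-1$, and $\varphi\wedge\varphi'$ has order $M_p$ at $p$. Suppose that all other lines through a crossing $p$ are contracted, with multiplicities $2t_j-1$. Then $\varphi$ vanishes at $p$ to order at least $\sum t_j$. So $M_p\geqslant2\sum t_j$, whereas $M_p=\sum(2t_j-1)$.

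3. A reflection in $L'$ permutes the lines of $\widetilde R$ through $p$, so it preserves $L$. This gives the first two assertions. Take $L'=\{x=0\}$ and $f(p)=0$.

If $L'$ is contracted, then $u$ and $v$ are divisible by $x^t$. So $s_p,t_p\geqslant t$, and $s_p+t_p-1=2t-1$ forces equality.

If $L'$ is not contracted, its image lies in a line $L'^*$. If $L'^*=L^*$, then $v$ is divisible by $x^{m'+1}$ and $s_p>m'=M_p$, which is impossible. So we may take $L'^*=\{u=0\}$. Then $u$ is divisible by $x^{m'+1}$, so $t_p\geqslant m'+1$. The result follows from $s_p+t_p-1=m'$.
\end{proof}

\section{Combinatorics of the ramification divisor}\label{sec:comb}

From now on $\Gamma$ is non-arithmetic and $\chi(\Gamma)\leqslant1/48$. By Proposition~\ref{prop:volume},
\begin{equation}\label{eq:small}
\sum_C\frac me(k+\alpha)<\frac1{16}.
\end{equation}

\subsection{Components}

\begin{proposition}\label{prop:mirrors}
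Every component of $R$ is a mirror.
\end{proposition}

\begin{proof}
Let $C$ be a component with $e=1$. By~\eqref{eq:small} we have $k+\alpha<1/16$. The bundles $K$ and $A$ restrict to orbifold line bundles on $\Oc_C$, so $k,\alpha,r\in\frac1N\Z$. Adjunction gives $k+\langle C,C\rangle\geqslant h$. Since $r\geqslant m\langle C,C\rangle$ and $r\geqslant0$, we also have $\langle C,C\rangle\leqslant r$.

\smallskip\noindent\emph{Case $\alpha r=0$.} We claim that $k>h$. If $\alpha=0$, or if $r=0$ and $R^2>0$, the Hodge index theorem gives $C^2<0$, and the claim follows from adjunction.

Suppose instead that $r=0$ and $R^2=0$. Then $\eta\wedge\eta\equiv0$. Along $C$ the form $\eta$ does not vanish, because $df$ is degenerate there. So near $C$ the kernel of $\eta$ is a smooth field of complex tangent directions. The curve $C$ is an integral curve of this field, since $r=0$. By the Schwarz lemma, so is each line tangent to it. Hence $C$ is totally geodesic and $k=3h/2$, which proves the claim.

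Together with~\eqref{eq:schwarz}, the claim gives $h+1/N\leqslant k\leqslant3h/2$, so $h\geqslant2/N$. But $h<k<1/16$, which contradicts Lemma~\ref{lem:orb}(3).

\smallskip\noindent\emph{Case $\alpha,r>0$.} Here
$$k+\alpha=r+2\alpha\geqslant\frac3N,\qquad k+\alpha=\frac{k+r+3\alpha}2\geqslant\frac{h+3\alpha}2 .$$
So $N>48$ and $h+3/N<1/8$. By Lemma~\ref{lem:orb}(2), the signature is $(2,3,z)$ with $z\geqslant11$. For $z\geqslant13$ we have $h+3/N\geqslant(z-3)/6z>1/8$. Thus $z=11$, $N=66$ and $h=5/66$, and the inequalities leave only
$$\alpha=1/66,\qquad k=3/66.$$

Let $\gamma\in\Gamma$ generate the isotropy group of order $3$ of $\Oc_C$, and let $p$ be the corresponding fixed point. The degree of an orbifold line bundle on $\Oc_C$ has denominator prime to $3$ exactly when $\gamma$ acts trivially on the fibre at $p$. Since $k=1/22$, we get $\det d\gamma_p=1$, so $\gamma$ has three distinct eigenvalues. The same is then true of $\rho(\gamma)$, which also has order $3$. Its differential at $f(p)$ therefore has determinant $1$, and the denominator of $\alpha$ is prime to $3$. This contradicts $\alpha=1/66$.
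\end{proof}

Section~\ref{sec:local} now applies. By~\eqref{eq:mirror}, the inequality~\eqref{eq:small} becomes
\begin{equation}\label{eq:U}
U:=\sum_C\frac me(h+h')<\frac1{24},
\end{equation}
and~\eqref{eq:volume} gives $\chi(\Gamma)>U/2$. In particular every component satisfies
\begin{equation}\label{eq:each}
m(h+h')<\frac e{24},\qquad I\leqslant2mh<\frac e{12}.
\end{equation}

\subsection{Crossings}

\begin{proposition}\label{prop:simple}
At most two lines of $\widetilde R$ pass through any point.
\end{proposition}

\begin{proof}
Suppose that $\nu\geqslant3$ lines pass through $p$. For any one of them, Lemma~\ref{lem:orb}(1) gives $h\geqslant1/6-1/z_p$. We combine this with~\eqref{eq:each}.

If one of the lines has order $2$, then $h<1/12$ and $z_p\leqslant11$. So $I\geqslant2/11>1/6$, a contradiction. Hence all the lines have order at least $3$.

Two of the lines are not orthogonal. So the image of the stabilizer $\Gamma_p$ in $\PU(2)\cong{\rm SO}(3)$ contains rotations of order at least $3$ about two distinct axes. It is therefore tetrahedral, octahedral or icosahedral, and our lines correspond to poles of its rotations. Poles of order $3$ come in orbits of size $4$, $8$ or $20$. Poles of order $4$ or $5$ form a single orbit, of size $6$ or $12$ respectively.

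If one of the lines has order $3$, then $h<1/8$ and $z_p\leqslant23$, and $I<1/4$ gives $M_p\leqslant5$. In that case the lines form one tetrahedral orbit. So in all cases the lines form a single orbit, and
$$(e,\nu)=(3,4),\quad(4,6)\quad\text{or}\quad(5,12).$$
By Lemma~\ref{lem:local}(2) they are not contracted. Fix one of them, and drop the subscript $p$.

From $(\nu-1)/z\leqslant I<e/12$ we get $z\geqslant13$, $16$, $27$ respectively. In each case $h+1/z<e/24+1/z<1/4$, so the signature is $(2,3,z)$. In each case $2h>e/24$, so $m=1$. Then $I\leqslant2h<1/3$, so $p$ is the only crossing in $\Oc_C$.

Now $s+t=\nu$, and~\eqref{eq:st} gives $h'=1/6-t/z$ and $2s=z/6-2+t$. Hence
$$z=6(2\nu+2-3t),\qquad h+h'=\frac13-\frac{t+1}{z}.$$
The condition $h'>0$ means that $t\leqslant\nu/2$, and $h+h'$ is a decreasing function of $t$. Its values at $(\nu,t)=(4,2)$, $(6,3)$, $(12,5)$ are $5/24$, $1/5$, $8/33$. Each of these exceeds $e/24$, so~\eqref{eq:each} leaves only $(\nu,t,z)=(12,6,48)$.

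In that case the commutator subgroup of $\Gamma_p\subset{\rm U}(2)$ is the binary icosahedral group. A reflection of order $5$ in $\Gamma_p$ is the product of an element of this subgroup and a scalar whose order is divisible by $5$. That scalar lies in $\Gamma_p$, so $5$ divides $z$. This is a contradiction.
\end{proof}

\subsection{Counting the crossings}

Let $C$ be a non-contracted component. Let $P_0$ and $P_1$ be the sets of points of $\Oc_C$ where it crosses a contracted line and a non-contracted line, respectively. Put
$$n=|P_0|+|P_1|,\qquad c=h+\sum_{P_0\cup P_1}\frac1{z_p}.$$
By Lemma~\ref{lem:local}, we have $t_p\geqslant2$ on $P_1$, and
$$S=\sum_{P_0}\frac{t_p}{z_p},\qquad h'=c-\sum_{P_0\cup P_1}\frac{t_p}{z_p}.$$
In particular $P_0\neq\emptyset$. The identity $mh=2S-(h-h')$ can be written in the two forms
\begin{align}
mh&=\sum_{P_0}\frac{t_p+1}{z_p}-\sum_{P_1}\frac{t_p-1}{z_p},\label{eq:mh}\\
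c&=\sum_{P_0}\frac{t_p+2}{z_p}-(m-1)h-\sum_{P_1}\frac{t_p-2}{z_p}.\label{eq:c}
\end{align}

Next let $C_0$ be a contracted component, of order $e_0$ and multiplicity $2t-1$, and let $h_0=-\chi(\Oc_{C_0})$. At each crossing $p$ it meets a non-contracted line, of order $e_p$ and multiplicity $m_p$. Write $w_p$ for the order of $p$ in $\Oc_{C_0}$, and $z_p$ for its order on the other line. Equation~\eqref{eq:I} reads
\begin{equation}\label{eq:contr}
(t+1)h_0=\sum_p\frac{m_p}{w_p}.
\end{equation}
The stabilizer $\Gamma_p$ preserves both lines, and
\begin{equation}\label{eq:orders}
e_0\mid z_p,\qquad e_p\mid w_p,\qquad e_0w_p=e_pz_p=|\Gamma_p|.
\end{equation}

\begin{lemma}\label{lem:S}
Every non-contracted component satisfies $S<1/4$. Moreover $n\leqslant2$, and $c\in\{1/2,2/3\}$ if $n=2$.
\end{lemma}

\begin{proof}
Since $mh\geqslant S$, the component $C$ contributes at least $S/e$ to $U$. If $e\leqslant6$, this gives $U\geqslant S/6$.

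Suppose that $e\geqslant7$, and that $j$ points of $P_0$ correspond to the orbit of a contracted component $C_0$. They give $j$ distinct points of order at least $e$ on $\Oc_{C_0}$. So $h_0\geqslant j(1/6-1/e)$ by Lemma~\ref{lem:orb}(1). At each of these points $(2t-1)/e_0\geqslant t_p/z_p$. Hence the contracted components together contribute at least $(1/6-1/e)S$ to $U$, and again $U\geqslant S/6$.

Thus $S<1/4$ by~\eqref{eq:U}. Equation~\eqref{eq:c} gives $c\leqslant3S<3/4$, and we apply Lemma~\ref{lem:orb}(1).
\end{proof}

We now redistribute the contribution of each contracted component among its neighbours. For a non-contracted component, define $F$ and $\kappa$ by
$$F=m\Bigl(h+h'+\sum_{P_0}\frac{2t_p-1}{(t_p+1)z_p}\Bigr)=\kappa\sum_{P_0}\Bigl(1+\frac m{t_p+1}\Bigr).$$
By~\eqref{eq:contr} and~\eqref{eq:orders}, $U$ is the sum of $F/e$ over the orbits of non-contracted components.

\begin{lemma}\label{lem:kappa}
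We always have $\kappa\geqslant1/6$. If $n=1$, then $\kappa\geqslant c$. If $P_1\ne\emptyset$, then $m=1$, $c=1/2$, the set $P_0$ is a single point with $t=1$ and $z\in\{5,6\}$, and $\kappa=1/z+h'$.
\end{lemma}

\begin{proof}
\emph{Case $n=1$.} Write $d=cz$, so that $h=(d-1)/z$ and $h'=(d-t)/z$. Equation~\eqref{eq:mh} becomes $m(d-1)=t+1$. Since $h'>0$ and $m\geqslant1$, we get $|d-t-1|\leqslant1$. Therefore
$$F=\frac{m}{(t+1)z}\Bigl(d^2-(d-t-1)^2+2t-1\Bigr)\geqslant\frac{md^2}{(t+1)z}=c\Bigl(1+\frac m{t+1}\Bigr).$$
So $\kappa\geqslant c\geqslant1/6$.

\smallskip\noindent\emph{Case $|P_0|=2$.} Here $h\geqslant h'=c-S>1/4$, while $mh\leqslant2S<1/2$ by~\eqref{eq:mh}. So $m=1$ and $F>1/2$. The sum that multiplies $\kappa$ is at most $3$, so $\kappa>1/6$.

\smallskip\noindent\emph{Case $|P_0|=|P_1|=1$.} Let $t$ and $z$ refer to the point of $P_0$. By~\eqref{eq:c} we have $(t+2)/z\geqslant c\geqslant1/2$, while $t/z=S<1/4$. This forces $t=1$, $z\in\{5,6\}$ and $c=1/2$.

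Equation~\eqref{eq:c} now gives $(m-1)h\leqslant1/10$. On the other hand $(m+1)h=2/z+h'>1/3$ by~\eqref{eq:st}. These inequalities are incompatible for $m\geqslant2$, so $m=1$ and $h=1/z+h'/2$. Hence $F=\frac32(1/z+h')$, and $\kappa=1/z+h'>1/6$.
\end{proof}

\begin{proposition}\label{prop:config}
The lattice $\Gamma$ has a $(w,z)$-pair with $1/w+1/z=1/6$. Moreover $\chi(\Gamma)>1/72$.
\end{proposition}

\begin{proof}
Let $C_0$ be a contracted component, with $n_0\geqslant1$ crossings in $\Oc_{C_0}$. At each of them put
$$\beta_p=\frac1{w_p}\Bigl(1+\frac{m_p}{t+1}\Bigr).$$
By~\eqref{eq:contr} and Lemma~\ref{lem:orb}(1),
$$c_0:=\sum_p\beta_p=h_0+\sum_p\frac1{w_p}\geqslant\frac{n_0}6 .$$
Write $\kappa_p$ for the value of $\kappa$ on the non-contracted line through $p$. The definition of $\kappa$ gives
\begin{equation}\label{eq:mass}
U=\sum_{C_0}\ \sum_p\kappa_p\,\frac{w_p}{e_p}\,\beta_p\ \geqslant\ \frac1{36}\sum_{C_0}n_0 .
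\end{equation}

By Proposition~\ref{prop:volume} there is a non-contracted component, and every such component has $P_0\neq\emptyset$. So $\sum n_0\geqslant1$, which gives $U\geqslant1/36$ and $\chi(\Gamma)>1/72$. Since $U<1/24$, we have $\sum n_0=1$. There is thus exactly one orbit of contracted components $C_0$, exactly one orbit of non-contracted components $C$, and exactly one orbit of crossings between them.

Equation~\eqref{eq:mass} becomes $\kappa\,(w/e)\,c_0<1/24$, where $\kappa,c_0\geqslant1/6$ and $w/e$ is a positive integer. Hence $w=e$, $\kappa<1/4$ and $c_0<1/4$. By Lemma~\ref{lem:orb}(1), $\Oc_{C_0}$ has signature $(2,3,w)$. By~\eqref{eq:orders}, $e_0=z$.

Suppose that $P_1$ contains a point, of order $z'$ and local degree $t'$. By Lemma~\ref{lem:kappa} we have $m=t=1$ and $c=1/2$. The other line at that point lies in the orbit of $C$, so $t'=m+1=2$ and $z'\geqslant e$. Then~\eqref{eq:c} gives $z=6$. Equation~\eqref{eq:contr} reads $2(1/6-1/w)=1/w$, so $e=w=9$. It follows that
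$$\kappa=\frac16+h'=\frac12-\frac2{z'}\geqslant\frac5{18}>\frac14,$$
a contradiction.

So $n=1$ and $c\leqslant\kappa<1/4$, and $\Oc_C$ has signature $(2,3,z)$. Finally~\eqref{eq:mh} and~\eqref{eq:contr} read
$$m\Bigl(\frac z6-1\Bigr)=t+1,\qquad (t+1)\Bigl(\frac w6-1\Bigr)=m .$$
Multiplying them gives $(z-6)(w-6)=36$, that is, $1/w+1/z=1/6$. The two lines through a crossing form a $(w,z)$-pair.
\end{proof}

\section{Conclusion: proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

Let $\Gamma$ be non-arithmetic with $\chi(\Gamma)\leqslant1/48$. The definition of a pair is symmetric in its two lines. So by Propositions~\ref{prop:config} and~\ref{prop:pair}, after conjugation $\Gamma$ contains $\Gamma_w$ for some $w\in\{7,8,9,10,12\}$. By~\eqref{eq:chi} and Proposition~\ref{prop:config}, the index is
$$\frac{\chi(\Gamma_w)}{\chi(\Gamma)}<\frac{1/48}{1/72}<2 .$$
Hence $\Gamma=\Gamma_w$.

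It remains to see which of these five lattices are arithmetic. Let $d$ be the common denominator of the weights. By~\cite[\S12]{DM}, the lattice is arithmetic if and only if the sum of fractional parts $\sum_i\{j\mu_i\}$ equals $1$ or $4$ for every unit $j\not\equiv\pm1$ modulo $d$. The relevant sums are as follows.
$$
\begin{array}{c|c|c|l|c}
w&\mu&\chi(\Gamma_w)&\sum_i\{j\mu_i\}&\text{Arithmetic}\\ \hline
7&(7,7,7,29,34)/42&61/3528&3\text{ for }j=5&\text{no}\\
8&(4,4,4,17,19)/24&11/576&2\text{ for }j=7&\text{no}\\
9&(3,3,3,13,14)/18&13/648&4,\ 1\text{ for }j=5,\ 7&\text{yes}\\
10&(5,5,5,22,23)/30&37/1800&2\text{ for }j=13&\text{no}\\
12&(2,2,2,9,9)/12&1/48&4\text{ for }j=5&\text{yes}
\end{array}
$$
So $w\in\{7,8,10\}$. Conversely, these three lattices are non-arithmetic, and their Euler characteristics are distinct and smaller than $1/48$. This proves the theorem.\qed

\end{document}
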